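\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{bft}{Bonatti--Firmo Theorem}
\newtheorem*{ml}{Main Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Commuting diffeomorphisms in every dimension]
{Commuting diffeomorphisms close to the identity\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold of any dimension with nonzero Euler characteristic, and consider any family of commuting diffeomorphisms of $M$ which are $\epsilon$-close to the identity in the $C^r$-topology. For $r$ large and $\epsilon$ small, we find a point which no word of length at most $\epsilon^{-\theta r}$ moves by more than $\epsilon^{\theta r}$. Here $\theta>0$ depends only on $M$. In the analytic case the two bounds are exponential in $1/\epsilon$. No constant depends on the number of diffeomorphisms. Thus the fixed point theorem of Bonatti and Firmo for surfaces holds in every dimension up to an error smaller than any power of $\epsilon$.
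\end{abstract}

\maketitle

\section{Introduction}

The following result is due to Bonatti \cite{b1,b2} for a given number of generators, and to Firmo \cite{fi} in the form stated.

\begin{bft}
On a closed surface with nonzero Euler characteristic, the identity has a $C^1$-neighborhood in which every family of commuting diffeomorphisms has a common fixed point.
\end{bft}

This is the discrete counterpart of Lima's theorem \cite{li} on common zeros of commuting vector fields, and it gives compact leaves for foliations close to a trivial torus fibration over a surface. It has been developed in several directions \cite{ha,dff,fhp}, always by arguments of plane topology. In higher dimension, Molino and Turiel \cite{mt} bounded the smallest dimension of an orbit of an $\R^k$-action, and Bonatti \cite{b3} found a common zero for two commuting analytic vector fields in dimension four. There are also local results for vector fields in dimension three \cite{b3,bs,abs}. Bonatti and Santiago \cite{bs} describe the problem as wide open beyond surfaces, for diffeomorphisms as well as for vector fields.

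We show that in every dimension a commuting family close to the identity has a point which behaves like a common fixed point, to very high accuracy and for very long words. Let $\cV_r(\epsilon)$ be the set of $C^r$-diffeomorphisms at $C^r$-distance at most $\epsilon$ from the identity. A \emph{word of length $l$} in a family $\cF$ is a composition of $l$ elements of $\cF\cup\cF^{-1}$.

\begin{thm}\label{TA}
Let $M$ be a closed connected manifold with $\chi(M)\neq0$. There are $\theta>0$, an integer $r_0$, and for each integer $r\geq r_0$ a number $\epsilon_r>0$, with the following property. If $0<\epsilon\leq\epsilon_r$ and $\cF\subset\cV_r(\epsilon)$ is any family of commuting diffeomorphisms, then some point $p\in M$ satisfies
\[
\operatorname{dist}(w(p),p)\leq\epsilon^{\theta r}
\quad\text{for every word $w$ in $\cF$ of length at most }\epsilon^{-\theta r}.
\]
\end{thm}

For a real-analytic submanifold $M\subset\R^d$, let $\cV^\omega_\sigma(\epsilon)$ be the set of diffeomorphisms of $M$ which extend holomorphically to $M_\sigma=\{z\in\C^d\,;\,\operatorname{dist}(z,M)<\sigma\}$ with $|f(z)-z|\leq\epsilon$.

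\begin{thm}\label{TB}
Suppose in addition that $M$ is real-analytic, and let $\sigma>0$. There are $\theta_\sigma,\epsilon_\sigma>0$ such that, if $0<\epsilon\leq\epsilon_\sigma$ and $\cF\subset\cV^\omega_\sigma(\epsilon)$ is any family of commuting diffeomorphisms, then some point $p\in M$ satisfies
\[
\operatorname{dist}(w(p),p)\leq e^{-\theta_\sigma/\epsilon}
\quad\text{for every word $w$ in $\cF$ of length at most }e^{\theta_\sigma/\epsilon}.
\]
\end{thm}

As in Firmo's theorem, $\cF$ may be infinite and the constants do not depend on it. Closeness to the identity alone controls only words much shorter than $1/\epsilon$. The hypothesis $\chi(M)\neq0$ is necessary, since the time-$\epsilon$ map of a nonsingular vector field moves every point by an amount comparable to $\epsilon$. Applied to holonomy, the theorems are stability results of Nekhoroshev type for the fibration $M\times T^k\to M$: a nearby foliation has a leaf which shadows a fiber over a superpolynomially, or exponentially, large distance.

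Both theorems rest on an inequality for arbitrary families of vector fields.

\begin{thm}\label{TC}
Let $M$ be a closed connected manifold with $\chi(M)\neq0$. There are an integer $r_1$ and constants $C>0$, $\kappa\in(0,1]$ such that every nonempty family $\cX$ of vector fields of $C^{r_1}$-norm at most $1$ satisfies
\[
\min_{p\in M}\ \sup_{X\in\cX}|X(p)|\ \leq\ C\sup_{X,Y\in\cX}\big\|[X,Y]\big\|_0^{\kappa}.
\]
\end{thm}

When the brackets vanish this is Lima's theorem in every dimension, for sufficiently differentiable vector fields. A qualitative statement would not be enough here. Commuting diffeomorphisms need not embed in flows, and the vector fields we attach to them commute only approximately. We also obtain exact fixed points for groups generated by small elements at a polynomial cost.

\begin{cor}\label{CD}
In the setting of Theorem \ref{TA}, let $G$ be an abelian group of $C^r$-diffeomorphisms, $r\geq r_0$. Suppose that each $g\in G$ is, for all sufficiently small $\epsilon$, a word of length at most $\epsilon^{-\theta r}$ in $G\cap\cV_r(\epsilon)$. Then $G$ has a fixed point.
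\end{cor}

Let us compare the techniques. In \cite{b3,bs,abs} one studies the zeros of the fields $X-tY$, with $t$ constant. We let the coefficients depend on time and consider the equation $x'=\sum u_i(s)X_i(x)$, where the $u_i$ are very large random polynomials. The Poincar\'e--Hopf Theorem and a quantitative Sard argument in the manner of Yomdin \cite{yo} show that, at most times, some solution is \emph{slow}: its first derivatives obey bounds which do not depend on the size of the $u_i$. (Describing slow solutions by bounded derivatives is an idea of Kreiss \cite{kr}.) If the $X_i$ almost commute and are nowhere all small, the position of a slow solution almost determines one of the polynomials once the others are given. This is impossible when the polynomials have too many coefficients. We pass from diffeomorphisms to vector fields by the interpolating vector fields of Gelfreich and Vieiro \cite{gv1,gv2}, an explicit form of Neishtadt's averaging \cite{ne}. A last argument, which uses exact commutation, passes from the generators to long words.

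Our results do not settle the following question. \emph{Does the identity of $M$ have a $C^r$-neighborhood, for some $r$, in which every commuting family has an exact common fixed point?} Nor do they say anything about the $C^1$-topology.

\section{Notations and definitions}\label{sec:not}

From now on $M$ is a closed connected manifold of dimension $n\geq1$ with $\chi(M)\neq0$. By Nash's theorem \cite{na} we may assume that $M$ is a real-analytic and semialgebraic submanifold of the unit ball of some $\R^d$. If $M$ was given as an analytic manifold, the identification can be taken analytic \cite{gr}. It changes $\epsilon$, $\sigma$ and distances only by constant factors, which does not affect the theorems. We measure distances in $\R^d$ and put
\[
m=d+1 .
\]

We write $\iota:M\to\R^d$ for the inclusion and $\pi$ for the nearest point projection onto $M$, which is analytic near $M$. For $x\in M$, the map $\Pi_x=D\pi(x)$ is the orthogonal projection onto $T_xM$. The $C^j$-norm of a function on $M$ is $\|\cdot\|_j$. A vector field $X$ is regarded both as a derivation and as the map $X\iota:M\to\R^d$. It is \emph{polynomial of degree at most $D$} if $X(x)=\Pi_xP(x)$ for a polynomial map $P$ of degree at most $D$. The same term is used for a time-dependent field $\Pi_xP(s,x)$.

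The letters $C,c$ denote positive constants which may change from line to line. They depend only on $M$, and on $r$ or $\sigma$ when these are in play.

Let $D\geq2$. A subset of a Euclidean space is \emph{$D$-tame of type $\tau$} if it is defined by a first order formula over $\R$ with at most $\tau$ variables and at most $\tau$ polynomial equalities and inequalities, all of degree at most $\tau D$. \emph{No condition is imposed on the coefficients.} A map is $D$-tame if its graph is. In all our uses the type is bounded in terms of $M$, and we omit it.

The set $M$ and the map $x\mapsto\Pi_x$ are fixed semialgebraic objects. Tameness is preserved by any bounded number of operations which have a first order definition. Examples are projecting a set, restricting it to a line, differentiating a map, taking its points of continuity, and choosing the lexicographically least point in each fiber of a compact set.

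\section{Some known results}

We use the following classical facts.

\begin{lemma}\label{known}
\leavevmode
\begin{enumerate}
\item\label{k1} A $D$-tame subset of $\R$ has at most $D^{a}$ connected components, where $a$ depends only on the type.
\item\label{k2} Let $x:E\to\R^d$ be a semialgebraic map, with $E\subset\R^l$. Then $x$ is of class $C^1$ on an open subset of $\R^l$ which is contained in $E$ and has full Lebesgue measure in $E$.
\item\label{k3} Let $P$ be a polynomial map with a zero. On each bounded set one has $\operatorname{dist}(x,P^{-1}(0))\leq A|P(x)|^\alpha$ for some $A,\alpha>0$.
\item\label{k4} If $h\in C^r(M)$ and $D\geq r$, there is a polynomial $P$ of degree at most $D$ such that $\|h-P\|_j\leq CD^{j-r}\|h\|_r$ for $0\leq j\leq r$.
\item\label{k5} If $h\in C^{2m}(M)$, then $\|h\|_m\leq C\|h\|_0^{1/2}\|h\|_{2m}^{1/2}$.
\end{enumerate}
\end{lemma}

Item (\ref{k1}) follows from the degree bounds in quantifier elimination \cite[Chapter~14]{bpr}. For item (\ref{k2}) and the \L ojasiewicz inequality (\ref{k3}) see \cite{bcr}. Item (\ref{k4}) is the Jackson theorem of \cite{bbl}, applied to a compactly supported extension of $h$. Item (\ref{k5}) is the Landau--Kolmogorov interpolation inequality.

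\section{Preparing the proof of Theorems \ref{TA} and \ref{TB}}

Two lemmas link the diffeomorphisms to Theorem \ref{TC}. The first provides almost commuting logarithms. Its construction is that of \cite{gv1,gv2}; we prove the estimates we need. Let $r_1$ be as in Theorem \ref{TC} and put $r_0=2r_1$.

\begin{lemma}\label{log}
Let $\cV=\cV_r(\epsilon)$ with $r\geq r_0$, or let $\cV=\cV^\omega_\sigma(\epsilon)$. Put $\beta=\epsilon^{r/2}$ in the first case and $\beta=e^{-c/\epsilon}$, with a suitable $c>0$, in the second. For $\epsilon$ small one can attach to each $f\in\cV$ a vector field $X_f$ so that:
\begin{enumerate}
\item $\|X_f\|_{r_1}\leq C$;
\item $|f(p)-p|\leq2|X_f(p)|+C\beta$ for all $p\in M$;
\item $\|[X_f,X_g]\|_0\leq C\beta$ whenever $f,g\in\cV$ commute.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Delta h=h\circ f-h$. For an integer $q$ to be chosen, set
\[
\ell(y)=\sum_{j=1}^q\frac{(-1)^{j-1}}{j}\,y^j,\qquad
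\cL_f=\ell(\Delta),\qquad X_f(p)=\Pi_p\big(\cL_f\iota(p)\big).
\]
The operator $\cL_f$ has norm at most $2^{q+1}$ on $C^0(M)$. If $f$ and $g$ commute, so do $\cL_f$ and $\cL_g$. We shall compare $\cL_f$ with the derivation $X_f$.

Since $\ell$ is a truncation of $\log(1+y)$,
\[
\ell(y+z+yz)-\ell(y)-\ell(z)=\sum c_{ab}\,y^az^b,
\]
where the sum is over $a,b\leq q$ with $a+b>q$, and $\sum|c_{ab}|\leq3^{q+1}$. From the identity $\Delta(h_1h_2)=(\Delta h_1)h_2+h_1\Delta h_2+\Delta h_1\Delta h_2$ we get
\[
\cL_f(h_1h_2)-h_2\cL_fh_1-h_1\cL_fh_2=\sum c_{ab}\,\Delta^ah_1\,\Delta^bh_2 .
\]
Given a function $h$ on $M$, let $\tilde h$ be an extension to $\R^d$ which equals $h\circ\pi$ near $M$. For $p\in M$ write
\begin{gather*}
\tilde h(x)=h(p)+D\tilde h(p)(x-p)+\sum_i(x_i-p_i)h_i(x),\\
h_i(x)=\int_0^1\big(\partial_i\tilde h(p+t(x-p))-\partial_i\tilde h(p)\big)\,dt .
\end{gather*}
Both $x_i-p_i$ and $h_i$ vanish at $p$, and $D\tilde h(p)=Dh(p)\Pi_p$. Hence
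\begin{equation}\label{defect}
\cL_fh(p)-X_fh(p)=\sum_i\sum c_{ab}\,\big(\Delta^a(x_i-p_i)\big)(p)\,(\Delta^bh_i)(p).
\end{equation}
Let $\delta$ be the supremum of $\|\cL_fh-X_fh\|_0$ over $f,g\in\cV$ and over the components $h$ of $\iota$ and of $X_g$. Put also
\[
R=\sum_{j=2}^q\frac{(-1)^{j-1}}{j}\Delta^{j-1}\iota .
\]
We claim that $q$ can be chosen so that (1) holds and
\begin{equation}\label{claim}
2^{q+1}\delta\leq C\beta,\qquad \|R\|_1\leq C\epsilon .
\end{equation}

\emph{The $C^r$ case.} Take $q=\lfloor r/2\rfloor$. The formula
\[
\Delta h(x)=\int_0^1D\tilde h\big(x+t(f(x)-x)\big)(f(x)-x)\,dt
\]
gives $\|\Delta h\|_j\leq C\epsilon\|h\|_{j+1}$ for $j\leq r$. As $2q\leq r$, it follows that $\|X_f\|_{q+1}\leq C\epsilon$ and $\|R\|_1\leq C\epsilon$. In particular (1) holds. For the functions $h$ under consideration we have $\|h_i\|_q\leq C$, so \eqref{defect} gives $\delta\leq C\epsilon^{q+1}$.

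\emph{The analytic case.} Now $\Delta$ also acts on holomorphic functions. Suppose that $h$ is holomorphic and bounded by $A$ on a complex ball of radius $t\leq\sigma$ centered on $M$. By Cauchy's inequality, $\Delta h$ is bounded by $A/100$ on the concentric ball of radius $t-200\epsilon$. Take $q=\lfloor\varrho/(400\epsilon)\rfloor$, where $\varrho\leq\sigma$. Then $\cL_f\iota$ and $R$ are bounded by $C\epsilon$ on $M_{\sigma/2}$, which gives (1) and the bound on $R$.

Fix $\varrho$ small in terms of $M$ and $\sigma$. For the functions $h$ under consideration, $h\circ\pi$ is then holomorphic and bounded by $C$ on $M_{2\varrho}$. So the $h_i$ are holomorphic and bounded by $C$ on the ball of radius $\varrho$ about $p$. By \eqref{defect}, $\delta\leq C(3/100)^{q+1}$, and \eqref{claim} holds with $c=\varrho/400$.

\smallskip
It remains to deduce (2) and (3) from \eqref{claim}. We have
\[
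\cL_f\iota(p)=f(p)-p+R(f(p))-R(p),
\]
and $R$ is $\frac12$-Lipschitz for small $\epsilon$. Thus $|f(p)-p|\leq2|\cL_f\iota(p)|\leq2|X_f(p)|+C\delta$. Finally,
\[
X_f(X_g\iota)-\cL_f\cL_g\iota=(X_f-\cL_f)(X_g\iota)+\cL_f(X_g\iota-\cL_g\iota)
\]
has $C^0$-norm at most $C\,2^{q+1}\delta$. Exchanging $f$ and $g$ and subtracting gives (3).
\end{proof}

A point which the generators move by $\eta$ may be driven away by words of length about $\epsilon^{-1}\log(1/\eta)$. The second lemma says that a well chosen nearby point stays much longer. It is proved in Section \ref{sec:trap}.

\begin{lemma}\label{trap}
There are $\gamma,\epsilon_*,\eta_*>0$, depending only on $M$, with the following property. Let $\cF\subset\cV_2(\epsilon_*)$ be a commuting family and let $0<\eta\leq\eta_*$. Suppose that some $p_0\in M$ satisfies $|f(p_0)-p_0|\leq\eta$ for all $f\in\cF$. Then some $p\in M$ satisfies $|w(p)-p|\leq\eta^{1/3}$ for all words $w$ in $\cF$ of length at most $\eta^{-\gamma}$.
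\end{lemma}

\section{Proof of Theorems \ref{TA} and \ref{TB}}

We assume Theorem \ref{TC}, which is proved in the next section. Apply it to the fields $X_f$, $f\in\cF$, of Lemma \ref{log}, divided by a common constant. It gives a point $p_0$ with $|X_f(p_0)|\leq C\beta^\kappa$ for all $f\in\cF$. By item (2) of that lemma,
\[
|f(p_0)-p_0|\leq C\beta^\kappa\leq\beta^{\kappa/2}\qquad(f\in\cF)
\]
when $\epsilon$ is small. We also have $\cF\subset\cV_2(\epsilon_*)$ for small $\epsilon$; in the analytic case this follows from Cauchy's inequalities.

Apply Lemma \ref{trap} with $\eta=\beta^{\kappa/2}$, and put $\lambda=\frac\kappa2\min\{\gamma,\frac13\}$. We obtain a point which all words of length at most $\beta^{-\lambda}$ move by at most $\beta^\lambda$. The number $\lambda$ depends only on $M$. This proves Theorem \ref{TA} with $\theta=\lambda/2$, and Theorem \ref{TB} with $\theta_\sigma=c\lambda$. \qed

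\begin{proof}[Proof of Corollary \ref{CD}]
Let $p_\epsilon$ be the point given by Theorem \ref{TA} for the family $G\cap\cV_r(\epsilon)$. Each $g\in G$ satisfies $|g(p_\epsilon)-p_\epsilon|\leq\epsilon^{\theta r}$ for all small $\epsilon$. So $G$ fixes every accumulation point of $p_\epsilon$ as $\epsilon\to0$.
\end{proof}

\section{The main lemma}

Theorem \ref{TC} will be reduced to a statement about polynomial vector fields.

\begin{ml}
There are positive integers $b$ and $D_0$, depending only on $M$, with the following property. Let $D\geq D_0$, and let $Y_1,\ldots,Y_k$ be polynomial vector fields of degree at most $D$ such that
\[
k\leq D^{n+1},\qquad \|Y_i\|_m\leq2,\qquad \|[Y_i,Y_j]\|_m\leq D^{-b}
\]
for all $i,j$. Then there is $x\in M$ with $|Y_i(x)|<1/D$ for all $i$.
\end{ml}

Let $V(s,x)$ be a smooth time-dependent vector field on $M$. Consider the operator $L=\partial_s+V$ on functions of $(s,x)$, and put $\Phi_j=L^j\iota$. Thus $\Phi_j(s,x)\in\R^d$ is the $j$-th derivative, at time $s$, of the trajectory which is at $x$ at that time.

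\begin{defn}
The pair $(s,x)$ is \emph{$K$-slow} for $V$ if $|\Phi_j(s,x)|\leq K^j$ for $1\leq j\leq m$.
\end{defn}

We state two technical lemmas, whose proofs are in Section \ref{sec:tech}. The first is the only place where $\chi(M)\neq0$ is used. It assumes nothing about the size of $V$.

\begin{lemma}\label{slow}
There is a positive integer $a$, depending only on $M$, such that the following holds for large $D$ and $K=D^a$. If $V$ is polynomial of degree at most $2D$ in $(s,x)$, then the set of $s\in[0,1]$ for which some pair $(s,x)$ is $K$-slow has measure at least $3/4$.
\end{lemma}

From now on $K=D^a$. We identify a real polynomial $v(s)$ of degree less than $m$ with the point $(v(0),v'(0),\ldots,v^{(m-1)}(0))$ of $\R^m$, and denote by $|v|_\infty$ the maximum norm of this point. Given vector fields $Y_1,\ldots,Y_k$, a \emph{control} is a list $u=(u_1,\ldots,u_k)$ of such polynomials. It defines the field
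\[
V^u(s,x)=\sum_{i=1}^ku_i(s)Y_i(x).
\]

\begin{lemma}\label{rigid}
There is a positive integer $a_1$, depending only on $M$, such that the following holds for large $D$ and for all $k,\Lambda\geq1$. Let $Y_1,\ldots,Y_k$ be smooth vector fields with
\[
\|Y_i\|_m\leq2,\qquad\|[Y_i,Y_j]\|_m\leq(k\Lambda)^{-m}
\]
for all $i,j$. Let $u,\tilde u$ be controls whose components lie in $[-3\Lambda,3\Lambda]^m$ and agree except for the $i$-th. Suppose that $(0,x)$ is $K$-slow for both $V^u$ and $V^{\tilde u}$, and that $|Y_i(x)|\geq1/D$. Then $|u_i-\tilde u_i|_\infty\leq D^{a_1}$.
\end{lemma}

\subsection{Proof of the Main Lemma}

Suppose for a contradiction that $\max_i|Y_i(x)|\geq1/D$ for all $x\in M$. Let $\Lambda\geq1$ be a number, to be fixed at the end, such that
\begin{equation}\label{bLambda}
D^{-b}\leq(k\Lambda)^{-m}.
\end{equation}
Put $Q=[-3\Lambda,3\Lambda]^m$ and $\Theta=D^{a_1}$.

\smallskip
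\emph{Few controls have a slow pair at time $0$.} Fix $i$, and fix $u_j\in Q$ for all $j\neq i$. Let $Z$ be the set of $(u_i,x)\in Q\times M$ such that $(0,x)$ is $K$-slow for $V^u$ and $|Y_i(x)|\geq1/D$. This set is compact and $D$-tame. Its type does not depend on $k$, because the terms with $j\neq i$ add up to a single polynomial field.

Let $E\subset Q$ be the projection of $Z$. For $v\in E$ let $x(v)$ be the lexicographically least point with $(v,x(v))\in Z$. Let $E_0$ be the set of interior points of $E$ at which $x(\cdot)$ is continuous. By Lemma \ref{known}(\ref{k2}), $E_0$ has the same measure as $E$.

The set $E_0$ contains no translate of the cube $[0,2\Theta]^m$. Indeed, the boundary of such a cube is a sphere of dimension $m-1=d$, which $x(\cdot)$ would map continuously to $\R^d$. By the Borsuk--Ulam Theorem, two opposite points $v,\tilde v$ would satisfy $x(v)=x(\tilde v)$. Since $|v-\tilde v|_\infty=2\Theta$, this would contradict Lemma \ref{rigid}.

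Let $e_1,\ldots,e_m$ be the standard basis of $\R^m$ and define
\[
E_j=\{v\,;\ v+[0,2\Theta]e_j\subset E_{j-1}\},\qquad1\leq j\leq m .
\]
These sets are $D$-tame, and we have just seen that $E_m=\emptyset$. By Lemma \ref{known}(\ref{k1}), a line parallel to $e_j$ meets $E_{j-1}$ in at most $D^{a_2}$ intervals, where the integer $a_2$ depends only on $M$. Each interval loses length at most $2\Theta$ when we pass to $E_j$. By Fubini's Theorem,
\begin{equation}\label{vol}
\operatorname{vol}(E)\leq2m\Theta D^{a_2}(6\Lambda)^{m-1}.
\end{equation}

\smallskip
\emph{A random control.} Choose $u_1,\ldots,u_k$ independently and uniformly in $[-\Lambda,\Lambda]^m$. Fix $s\in[0,1]$. The shift $v\mapsto v(s+\cdot)$ is a unipotent linear map of $\R^m$, of norm less than $3$ for $|\cdot|_\infty$. Hence the polynomials $u_i(s+\cdot)$ are independent, lie in $Q$, and have densities at most $(2\Lambda)^{-m}$.

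The pair $(s,x)$ is $K$-slow for $V^u$ exactly when $(0,x)$ is $K$-slow for the shifted control. At any $x$ we have $|Y_i(x)|\geq1/D$ for some $i$. For each $i$ we condition on the other components and use \eqref{vol}. It follows that the probability that there is a $K$-slow pair at time $s$ is at most
\[
k\cdot\frac{2m\Theta D^{a_2}(6\Lambda)^{m-1}}{(2\Lambda)^m}
\leq\frac{m\,3^{m-1}D^{\,n+1+a_1+a_2}}{\Lambda}.
\]

Now take $\Lambda=D^{n+2+a_1+a_2}$ and $b=m(2n+3+a_1+a_2)$, so that \eqref{bLambda} holds. For large $D$ the probability above is at most $1/2$, for every $s\in[0,1]$. On the other hand, Lemma \ref{slow} applies to every $V^u$, so the average of this probability over $s\in[0,1]$ is at least $3/4$. This contradiction proves the Main Lemma. \qed

\subsection{Proof of Theorem \ref{TC}}

Take $r_1=\max\{2m+1,\,m+b+2\}$. Let $\rho$ be the left side of the inequality, and let $\beta=\sup\|[X,Y]\|_0$. We may assume $\rho>0$. Let $D$ be the least integer which exceeds both $3/\rho$ and a large constant depending on $M$. Since $\rho\leq C$, we have $D\leq C/\rho$.

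Cover $M$ by at most $CD^n$ balls of radius $c/D$. For each ball choose a field of $\cX$ whose norm at the center is at least $3/D$. If $c$ is small, its norm is at least $2/D$ on the whole ball. We obtain $X_1,\ldots,X_k\in\cX$ with $k\leq D^{n+1}$ and $\max_i|X_i|\geq2/D$ everywhere.

By Lemma \ref{known}(\ref{k4}) there are polynomial vector fields $Y_i$ of degree at most $D$ with $\|X_i-Y_i\|_{m+1}\leq CD^{-b-1}$. Thus $\|Y_i\|_m\leq2$, and $\max_i|Y_i|\geq1/D$ everywhere. By Lemma \ref{known}(\ref{k5}),
\[
\|[Y_i,Y_j]\|_m\leq\|[X_i,X_j]\|_m+CD^{-b-1}\leq C\beta^{1/2}+\tfrac12D^{-b}.
\]
The Main Lemma forces the right side to exceed $D^{-b}$. Therefore $\rho\leq C/D\leq C\beta^{1/(2b)}$. \qed

\section{Proof of Lemma \ref{trap}}\label{sec:trap}

We call the elements of $\cF\cup\cF^{-1}$ \emph{letters}. For $\epsilon_*$ small, the letters are $C\epsilon_*$-close to the identity in $C^2$ and move $p_0$ by at most $2\eta$. We work in the chart given by orthogonal projection onto the tangent space at $p_0$, so that $p_0=0\in\R^n$. Throughout, $\eta$ is small in terms of $M$.

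\smallskip
\emph{Step 1: commuting linear models.} For a letter $f$ put $A_f=Df(0)$. We may assume $\|A_f-I\|\leq1/4$. Differentiating $fg=gf$ at $0$ gives $\|A_fA_g-A_gA_f\|\leq C\eta$.

Choose letters $f_1,\ldots,f_l$, with $l\leq n^2$, so that the $A_{f_i}-I$ form a basis of the span of all the $A_f-I$, whose volume is at least half the supremum over all such bases. By Cramer's rule,
\[
A_f-I=\sum_it_i(f)(A_{f_i}-I),\qquad|t_i(f)|\leq2 .
\]
Apply Lemma \ref{known}(\ref{k3}) to the equations saying that $l$ matrices commute. It gives commuting real matrices $B_i$ with $\|B_i-A_{f_i}\|\leq C\eta^\alpha$, where $\alpha\in(0,\frac12]$ depends only on $n$. The matrices $B_f=I+\sum t_i(f)(B_i-I)$ commute with one another. They satisfy $\|B_f-A_f\|\leq C\eta^\alpha$ and $\|B_f-I\|\leq1/2$.

Put $\nu=\eta^\alpha$ and pass to the coordinate $y=\eta^{-1/2}x$. By Taylor's formula, every letter satisfies
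\begin{equation}\label{lin}
|f(y)-B_fy|\leq C\nu\qquad\text{for }|y|\leq2^{n^2}.
\end{equation}

\smallskip
\emph{Step 2: a spectral gap.} The $B_f$ are upper triangular in a common orthonormal basis of $\C^n$. Let $\zeta_1(f),\ldots,\zeta_n(f)$ be the diagonal entries, and put
\[
\lambda_i=\sup_f\big|\log|\zeta_i(f)|\big| .
\]
Let $t=1/(6n4^n)$. The $n+1$ numbers $\mu=\nu^{t4^j}$, $0\leq j\leq n$, give disjoint intervals $(\mu^4,\mu]$. Fix one of them whose interval contains no $\lambda_i$. Note that
\begin{equation}\label{mu}
\mu\leq\nu^t\qquad\text{and}\qquad\nu\leq\mu^{6n}.
\end{equation}

Call $i$ \emph{neutral} if $\lambda_i\leq\mu^4$. For each other index $i$ choose a letter $g_i$ with $\big|\log|\zeta_i(g_i)|\big|>\mu$. Consider the products
\[
F=\prod g_i^{k_i},\qquad B=\prod B_{g_i}^{k_i},\qquad k_i\in\{0,\ldots,n\},
\]
taken over the non-neutral indices. Given the other exponents, at most one value of $k_i$ puts the modulus of the $i$-th diagonal entry of $B$ in $(e^{-\mu/2},e^{\mu/2})$. So we can fix the exponents in such a way that this happens for no non-neutral $i$. The word $F$ has length at most $n^2$, and by \eqref{lin},
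\[
F(y)=By+E(y),\qquad|E(y)|\leq C\nu\quad\text{for }|y|\leq1 .
\]

The neutral diagonal entries of $B$ have moduli between $e^{-n^2\mu^4}$ and $e^{n^2\mu^4}$. Hence the circles $|z|=e^{\pm\mu/4}$ are at distance at least $c\mu$ from the spectrum of $B$. On these circles the resolvents of $B$ and $B^{-1}$ have norm at most $C\mu^{-n}$, by Cramer's rule. Let $P^-$, $P^0$, $P^+$ be the spectral projections of $B$ for the parts of the spectrum inside, between and outside the two circles. They are real and commute with every $B_f$. Cauchy's formula gives
\begin{equation}\label{hyp}
\|B^jP^-\|+\|B^{-j}P^+\|\leq C\mu^{-n}e^{-\mu j/4}\quad(j\geq0),\qquad\|P^0\|\leq C\mu^{-n}.
\end{equation}

The joint eigenvalues of the $B_f$ on the range of $P^0$ are the neutral $\zeta_i$. Put the restrictions to this range in triangular form, in a common orthonormal basis. In a product of $j$ triangular matrices, each entry is a sum of at most $C(j+1)^{n-1}$ terms, and each term has at most $n-1$ off-diagonal factors. The diagonal factors have modulus at most $e^{\mu^4}$. So for any letters $h_1,\ldots,h_j$,
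\begin{equation}\label{neutral}
\|B_{h_1}\cdots B_{h_j}P^0\|\leq C\mu^{-4(n-1)}\mu^{-n}=C\mu^{4-5n}\qquad\text{if }j\leq\mu^{-4}.
\end{equation}

\smallskip
\emph{Step 3: a long orbit of $F$.} Put
\[
T=\lfloor\mu^{-1}\rfloor,\qquad N=\lceil\mu^{-2}\rceil,\qquad J=TN .
\]
Then $2Jn^2+T\leq\mu^{-4}$. To a sequence $(y_0,\ldots,y_{2J})$ in the closed unit ball associate the sequence
\[
y_j^*=\sum_{0\leq i<j}B^{j-1-i}(P^-+P^0)E(y_i)-\sum_{j\leq i<2J}B^{j-1-i}P^+E(y_i).
\]
By \eqref{mu}, \eqref{hyp} and \eqref{neutral}, $|y_j^*|\leq C\mu^{-5n}\nu\leq1/2$. Brouwer's Theorem gives a sequence with $y_j^*=y_j$ for all $j$. It satisfies
\[
y_{j+1}=F(y_j),\qquad|y_j|\leq\tfrac12,\qquad P^0y_0=0 .
\]

\smallskip
\emph{Step 4: the middle of this orbit is trapped.} We claim that for every word $w$ of length $l\leq T$,
\begin{equation}\label{ind}
|w(y_j)|\leq\tfrac12\qquad\text{whenever }lN\leq j\leq2J-lN .
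\end{equation}
This holds for $l=0$. Assume it for lengths less than $l$, let $w$ have length $l$, and put $z_j=w(y_j)$. By the induction hypothesis and \eqref{lin},
\[
|z_j|\leq\tfrac34+C\nu\leq1\qquad\text{for }(l-1)N\leq j\leq2J-(l-1)N .
\]
Since $w$ commutes with $F$, we have $z_{j+1}=F(z_j)$. So for $j$ in the range of \eqref{ind},
\begin{align*}
P^-z_j&=B^NP^-z_{j-N}+\sum_{i=0}^{N-1}B^iP^-E(z_{j-1-i}),\\
P^+z_j&=B^{-N}P^+z_{j+N}-\sum_{i=0}^{N-1}B^{-i-1}P^+E(z_{j+i}).
\end{align*}
By \eqref{hyp}, both vectors have norm at most $C\mu^{-n}(e^{-1/(4\mu)}+\nu/\mu)$.

The point $z_j=wF^j(y_0)$ is reached from $y_0$ by applying at most $\mu^{-4}$ letters. Each letter is applied at a point where \eqref{lin} is valid: by Step 3 for the letters of $F^j$, and by the induction hypothesis for those of $w$. As $P^0y_0=0$, estimate \eqref{neutral} gives $|P^0z_j|\leq C\mu^{-5n}\nu$. By \eqref{mu}, the three bounds tend to $0$ with $\eta$. This proves \eqref{ind}.

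The index $j=J$ is allowed in \eqref{ind} for every $l\leq T$. Let $p$ be the point of $M$ with coordinate $y_J$. Then $|w(p)-p|\leq C\eta^{1/2}\leq\eta^{1/3}$ for all words of length at most $1/\mu$. Since $1/\mu\geq\eta^{-\alpha t}$, the lemma holds with $\gamma=\alpha t$. \qed

\section{Proofs of technical lemmas}\label{sec:tech}

\subsection{Proof of Lemma \ref{slow}}

For the moment let $K\geq1$ be arbitrary. For $0\leq l\leq m-1$ define
\begin{gather*}
S_l=\big\{(s,x)\in[0,1]\times M\,;\ |\Phi_j(s,x)|\leq K^j\text{ for }1\leq j\leq l\big\},\\
\Psi_l=(\Phi_0,\,K^{-1}\Phi_1,\,\ldots,\,K^{-l}\Phi_l).
\end{gather*}
Thus $S_0=[0,1]\times M$. The map $\Psi_l$ has at most $md$ real coordinates, and on $S_l$ they take values in $[-1,1]$. Call a point $(s,x)\in S_l$ \emph{$l$-bad} if
\[
|\partial_s\Psi_l(s,x)+D_x\Psi_l(s,x)\,\xi|\geq K\qquad\text{for every }\xi\in T_xM .
\]
The $l$-bad points form a compact $D$-tame set. Its type does not depend on $K$, which enters only through coefficients. Let $I_l\subset[0,1]$ be its projection.

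\smallskip
\emph{The bad times are rare.} For $s\in I_l$ let $x(s)$ be the lexicographically least point such that $(s,x(s))$ is $l$-bad. Put $\psi(s)=\Psi_l(s,x(s))$. By Lemma \ref{known}(\ref{k2}), $x(s)$ is of class $C^1$ on an open subset $I_l'$ of full measure in $I_l$. Taking $\xi=x'(s)$ shows that $|\psi'|\geq K$ on $I_l'$.

Let $\psi_i$ be a coordinate of $\psi$. By Lemma \ref{known}(\ref{k1}), each level set of $\psi_i$ has at most $D^{a_0}$ components, where the integer $a_0$ depends only on $M$. For all but countably many levels these components are points. Hence
\[
\int_{I_l'}|\psi_i'(s)|\,ds=\int_{-1}^1\#\{s\in I_l'\,;\ \psi_i(s)=v\}\,dv\leq2D^{a_0}.
\]
Summing over $i$, we find that $I_l$ has measure at most $2mdD^{a_0}/K$. Take $a=a_0+1$ and $K=D^a$. For large $D$, the union of the $I_l$ has measure at most $1/4$.

\smallskip
\emph{At any other time there is a slow pair.} Fix $s\in[0,1]$ outside this union. For $x\in M$ let $l(x)$ be the largest $l\leq m-1$ such that $(s,x)\in S_l$, and put
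\[
\Omega(x)=\big\{\xi\in T_xM\,;\ |\partial_s\Phi_j(s,x)+D_x\Phi_j(s,x)\,\xi|<K^{j+1}\text{ for }0\leq j\leq l(x)\big\}.
\]
This set is convex. It is nonempty because $(s,x)$ is not $l(x)$-bad.

The sets $S_l$ are closed, so $l(y)\leq l(x)$ for $y$ near $x$. Consequently, a continuous vector field whose value at $x$ lies in $\Omega(x)$ has its value in $\Omega(y)$ at every nearby $y$. A partition of unity now gives a continuous vector field $W$ with $W(x)\in\Omega(x)$ for all $x\in M$.

Since $\chi(M)\neq0$, the vector field $V(s,\cdot)-W$ vanishes at some point $x$. At this point,
\[
|\Phi_{j+1}(s,x)|=|\partial_s\Phi_j(s,x)+D_x\Phi_j(s,x)\,W(x)|<K^{j+1}\qquad\text{for }0\leq j\leq l(x).
\]
If $l(x)<m-1$, this gives $(s,x)\in S_{l(x)+1}$, against the definition of $l(x)$. So $l(x)=m-1$, and the same inequalities say that $(s,x)$ is $K$-slow. \qed

\subsection{Proof of Lemma \ref{rigid}}

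Put $Y=Y_i$, $\varphi=\tilde u_i-u_i$, $L=\partial_s+V^u$ and $\tilde L=L+\varphi Y$. Write $G_{p,q}=L^qY^p\iota$. Then
\[
\tilde LG_{p,q}=G_{p,q+1}+\varphi\,G_{p+1,q}+\varphi\,[Y,L^q]\,Y^p\iota,
\qquad
[Y,L^q]=\sum_{l=0}^{q-1}L^l\,[Y,V^u]\,L^{q-1-l}.
\]
By induction on $j$ we obtain
\begin{equation}\label{expand}
\tilde L^j\iota=\sum_{p+q\leq j}c^{\,j}_{p,q}\,G_{p,q}+R_j .
\end{equation}
Here $c^{\,0}_{0,0}=1$, $R_0=0$, coefficients with indices out of range are zero, and
\begin{align*}
c^{\,j+1}_{p,q}&=(c^{\,j}_{p,q})'+c^{\,j}_{p,q-1}+\varphi\,c^{\,j}_{p-1,q},\\
R_{j+1}&=\tilde LR_j+\sum_{p+q\leq j}c^{\,j}_{p,q}\,\varphi\,[Y,L^q]\,Y^p\iota .
\end{align*}
We examine the terms of \eqref{expand} at $(0,x)$, for $1\leq j\leq m$.

\begin{itemize}
\item The coefficient $c^{\,j}_{p,q}$ is a universal linear combination of products $\varphi^{(l_1)}\cdots\varphi^{(l_p)}$ with $(l_1+1)+\cdots+(l_p+1)=j-q$. Moreover $c^{\,j}_{1,0}=\varphi^{(j-1)}$. The other coefficients involve only derivatives of $\varphi$ of order at most $j-2$.

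\item The vector $G_{p,q}(0,x)$ is the $q$-th derivative of $Y^p\iota$ along the trajectory of $V^u$ through $(0,x)$. We have $\|Y^p\iota\|_q\leq C$, and $(0,x)$ is $K$-slow for $V^u$. The chain rule gives $|G_{p,q}(0,x)|\leq CK^q$.

\item The remainder $R_j$ is a sum of at most $C$ terms. Each is a product of factors $\varphi^{(l)}$ times a composition of at most $j$ operators applied to $\iota$. Exactly one of these operators is $[Y,V^u]$, and the others are $L$ or $Y$. The factors $\varphi^{(l)}$, $L$ and $[Y,V^u]$ number at most $j$ in all. The first two kinds contribute at most $Ck\Lambda$ each, and the bracket contributes at most $Ck\Lambda(k\Lambda)^{-m}$. Therefore $|R_j(0,x)|\leq C$.

\item We have $|\tilde L^j\iota(0,x)|\leq K^j$, because $(0,x)$ is $K$-slow for $V^{\tilde u}$.
\end{itemize}

For $0\leq j\leq m$, let $H_j$ be the maximum of $K$ and of the numbers $|\varphi^{(l)}(0)|^{1/(l+1)}$ with $0\leq l<j$. Since $G_{1,0}=Y$, isolating this term in \eqref{expand} gives
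\[
|\varphi^{(j-1)}(0)|\,|Y(x)|\leq CH_{j-1}^{\,j}.
\]
As $|Y(x)|\geq1/D$, it follows that $H_j\leq CDH_{j-1}$. Thus $H_m\leq(CD)^mK$, and
\[
|\varphi|_\infty\leq H_m^{\,m}\leq D^{a_1},\qquad a_1=m(m+a)+1,
\]
for large $D$. \qed

\end{document}
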